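# Necklace splitting, covers of definable groups, and the classification of Nash groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in an arbitrary o-minimal structure every connected abelian locally definable group is divisible, and every definably generated abelian group covers a definable group. This settles conjectures of Edmundo and of Eleftheriou and Peterzil. The proof rests on a necklace splitting theorem for paths in locally definable groups. We deduce a criterion for a noncommutative locally definable group to cover a definable group. Over the reals, we classify all connected Nash groups in terms of real algebraic groups, answering a question of Pillay.

## 1. Introduction

Baro, de Vicente and Otero [BVO] described the simply connected abelian locally Nash groups of dimension two, as a first step towards describing Nash groups. The other step is to descend from a cover, which may need infinitely many charts, to a group with finitely many. We solve two problems about this descent.

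### 1.1. Which groups cover a definable group?

Locally definable groups are the o-minimal counterpart of locally Nash groups; definitions are in §2. Eleftheriou and Peterzil conjectured that every connected, definably generated abelian group is divisible, contains a definable generic set, and covers a definable group [EP1, Conjecture A], [BEM, Conjecture 1.1]. The divisibility conjecture, for all connected abelian locally definable groups, goes back to Edmundo; see [BEM, Conjecture 1.2]. The best previous results are as follows.

- Eleftheriou and Peterzil [EP2] proved the conjecture for subgroups of $(R^n,+)$, with $R$ an o-minimal expansion of a real closed field.
- Over such fields, Berarducci, Edmundo and Mamino [BEM] bounded the $n$-torsion and the rank of discrete subgroups, and showed that the conjecture is equivalent to a convexity property.
- Baro, Eleftheriou and Peterzil [BEP] proved it for subgroups of torsion-free or linear abelian definable groups. They also proved it for subgroups of abelian semialgebraic groups, in structures compatible with $\mathbb R_{\mathrm{an,exp}}$.

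**Theorem A.** *In every o-minimal structure:*

1. *Every connected abelian locally definable group is divisible.*
2. *Every definably generated abelian group has a lattice isomorphic to some $\mathbb Z^k$. Thus it contains a definable generic set and covers a definable group.*

For a subset $A$ of an abelian group, let $A_j$ be the $j$-fold sumset $A+\dots+A$, and put $[n]A=\{na:a\in A\}$. Theorem A follows from a uniform statement.

**Theorem B.** *Let $X$ be a nonempty path-connected subset of an abelian locally definable group of dimension $d$, and let $A=X-X$.*

1. *$A_{nj+d+1}\subseteq [n]A_{j+d+1}$ for all $n\ge1$ and $j\ge0$.*
2. *$A_{2(d+2)}$ is covered by $\kappa(d)$ translates of $A_{d+2}$, where $\kappa(d)$ depends only on $d$.*

*The same holds for any nonempty path-connected subset of an abelian real Lie group of dimension $d$.*

Thus $A_{d+2}$ is an approximate subgroup, with a constant independent of the structure, the group and $X$. The last assertion answers the question on smooth curves in [BEP, §1]. The moment curve in $\mathbb R^d$ shows, by dimension, that at least $d/2$ summands can be needed.

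**Theorem C.** *A connected locally definable group $U$ covers a definable group if and only if it is definably generated and $U=D\cdot Z(U)$ for some definable set $D$.*

### 1.2. Which quotients are Nash groups?

Let $\mathbf H$ be a connected algebraic group over $\mathbb R$, not necessarily linear. Put $H=\mathbf H(\mathbb R)^0$ and $H'=[H,H]$. Let $\pi:\widetilde H\to H$ be the universal cover, and let $Z$ be the centre of $\widetilde H$.

By Hrushovski and Pillay [HP], every connected Nash group is locally Nash isomorphic to some $\widetilde H/\Gamma$, with $\Gamma\le Z$ discrete. Pillay [P2, §2.2] states the remaining classification problem: for which $\Gamma$ does this quotient have a compatible Nash structure?

Dimension one is due to Madden and Stanton [MS]. Bao, Chen and Hu [BCH] answered the question for commutative groups and classified these up to locally Nash isomorphism. Unpublished work of Pillay and Starchenko on that case is reported in [P2], which also describes the Hrushovski–Pillay theorem on affine Nash groups.

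Torsion-free semialgebraic subgroups of $H$ are contractible, and we identify them with their connected lifts to $\widetilde H$. Let $S$ be the largest such subgroup of $Z(H)$. Call $(\mathbf H,B,\Gamma)$ *admissible* if $B\le H$ is torsion-free and semialgebraic, $\Gamma\le Z$ is discrete, and:

- **(i)** $H'\subseteq KB$ for some compact $K\subseteq H$;
- **(ii)** $\Gamma$ acts properly and cocompactly on $\widetilde H/B$.

**Theorem D.**

1. *The locally Nash group $\widetilde H/\Gamma$ has a compatible Nash group structure if and only if the natural map $S\cap H'\to\widetilde H/\Gamma$ is proper and $Z/\overline{\Gamma S}$ is compact.*
2. *Each admissible triple determines such a structure $G(\mathbf H,B,\Gamma)$. Every compatible structure, and hence every connected Nash group, arises in this way.*
3. *The Nash homomorphisms $G(\mathbf H_1,B_1,\Gamma_1)\to G(\mathbf H_2,B_2,\Gamma_2)$ are exactly the maps induced by Lie homomorphisms $f:\widetilde H_1\to\widetilde H_2$ such that the graph of $df$ is the Lie algebra of an algebraic subgroup of $\mathbf H_1\times\mathbf H_2$, and*
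$$f(\Gamma_1)\subseteq\Gamma_2,\qquad \pi f(B_1)\subseteq H_2'B_2 .$$

The datum $B$ cannot be omitted. By (3), choosing $B$ to be either factor gives two nonisomorphic Nash structures on the locally Nash group $(\mathbb R\times\mathbb R_{>0})/\langle(1,2)\rangle$.

Theorems A–C are proved in §§2–5. The main idea is to apply the topological proof of the necklace splitting theorem (Hobby–Rice [HR], Alon [A]; see also Dold [D]) to the increments of a path in the group. This requires neither measures nor an exponential map. Theorem D is proved in §6, independently of §§3–5.

## 2. Preliminaries

In §§2–5, $M$ is a sufficiently saturated o-minimal structure. We assume no group or field structure on $M$.

A *locally definable group* $U$ is a countable union of definable subsets of some $M^n$, with group operations that are definable on definable sets. It is *definably generated* if a definable subset generates it. We use two standard facts; see also [EP1, §1].

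- **(F1)** $U$ has a Hausdorff group topology given by definable charts onto open subsets of $M^d$, where $d=\dim U$. Every definable subset is covered by finitely many charts [PS1, Proposition 2.2], [E, Theorem 2.3].
- **(F2)** Every definable family of nonempty subsets of $U$ has a definable choice function [E, Corollary 8.1]. This is automatic if $M$ expands an ordered group.

A subset is *compatible* if it meets every definable set in a definable set. The group is *connected* if it has no proper nonempty clopen compatible subset. A definable subset is *generic* if every definable subset is covered by finitely many of its left translates.

A *lattice* is a normal subgroup $\Gamma$ that meets every definable subset in a finite set and satisfies $U=\Gamma D$ for some definable $D$. Then $D$ is generic, because a definable $Y$ lies in $(\Gamma\cap YD^{-1})D$. Congruence modulo $\Gamma$ is a definable relation on $D$ with finite classes. Choosing lexicographically least representatives makes $U/\Gamma$ a definable group, with locally definable quotient map. To say that $U$ *covers a definable group* means that it has a lattice.

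A *path* is a finite concatenation of continuous definable maps on closed bounded intervals of $M$, each traversed in either direction. By the monotonicity theorem, after subdividing and deleting constant pieces, a nonconstant path in $U$ consists of injective pieces. We call these *arcs*. Let $U^0$ be the path component of the identity.

**Lemma 2.1.** *Every definable subset of $U$ is a finite union of path-connected definable sets. If $U$ is connected, then $U=U^0$.*

*Proof.* For the first claim it suffices to treat a cell $C$ in a chart. We show inductively that its projection $C_k$ to the first $k$ coordinates is path connected.

By (F2), $C_k\to C_{k-1}$ has a definable section $h$. For continuous definable $\beta:[a,b]\to C_{k-1}$, the lift $h\beta$ is continuous outside a finite set. Near each exceptional parameter there is another continuous definable lift: use the defining function if $C_k$ is a graph, and a constant last coordinate if $C_k$ is a band. These finitely many partial lifts can be joined inside the fibres, which are points or intervals. This proves the inductive step.

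It follows that the open subgroup $U^0$ is compatible, which gives the second claim. ∎

## 3. A Borsuk–Ulam theorem

Fix an abelian locally definable group $U$. A *graph* will be a finite graph without loops whose edges are copies of domains of arcs in $U$, glued at their endpoints. A finite product of graphs is a union of closed boxes, namely the products of edges and vertices. A *complex* $Q$ is a union of some of these boxes. Closedness, continuity and definability are tested on each box. Replacing every edge by the real interval $[0,1]$ gives an ordinary finite cell complex $|Q|$.

Let a finite group $G$ act on each factor graph, carrying each edge to a copy of the same interval by the identity map. If $Q$ is invariant under the diagonal action, then $G$ acts on both $Q$ and $|Q|$. Cohomology of spaces is Čech cohomology, and all coefficients are in $\mathbb F_p$ for a prime $p$.

**Proposition 3.1.** *Suppose that $G$ acts freely on $|Q|$ and that the characteristic map $H^k(G)\to H^k(|Q|/G)$ is nonzero. Let $G$ act on $U^r$ by locally definable homeomorphisms, and let $\Phi:Q\to U^r$ be continuous, definable and equivariant. If $\dim\Phi(Q)<k$, then the action on $\Phi(Q)$ is not free.*

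*Proof.* We pass to a compact Hausdorff space where classical topology applies. Step 3 follows the use of the Vietoris–Begle theorem in [EJP].

**Step 1: compactness.** A definable downward directed family $(F_s)$ of nonempty closed subsets of a closed box has a common point. Indeed, write the box as $I\times B$ and let $a=\sup_s\inf \mathrm{pr}_I(F_s)$. By directedness, $F_s$ meets $W\times B$ for every $s$ and every open interval $W\ni a$. By induction on dimension, the closures of the sets $\mathrm{pr}_B(F_s\cap(W\times B))$ have a common point $b$. Then $(a,b)$ lies in every $F_s$.

Consequently, a continuous definable map $\phi$ from a closed subset of a box to $M^n$ or $U^n$ has closed image. For $y$ in the closure of the image, apply the preceding statement to the closures of the sets $\phi^{-1}(V)$, with $V$ ranging over the open boxes about $y$ in a chart. A common point maps to $y$, since the target is Hausdorff.

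**Step 2: normality.** Disjoint closed definable sets $F_1,F_2\subseteq Q$ have disjoint open definable neighbourhoods.

If $Q$ is a box, a product of arcs gives a continuous definable injection $\iota:Q\to U^n$. By Step 1, $\iota F_1-\iota F_2$ is closed. It misses $0$, and so misses $V-V$ for some open definable $V\ni0$. The sets $\iota^{-1}(\iota F_i+V)$ are the required neighbourhoods.

In general, taking complements, we can cover each box of $Q$ by two closed definable sets missing $F_1$ and $F_2$ respectively. Take the two unions over all boxes, and then their complements in $Q$.

**Step 3: a compactification.** Let $\widehat Q$ be the Wallman space of maximal filters in the lattice of closed definable subsets of $Q$. Its basic closed sets are $\widehat F=\{\mathfrak u:F\in\mathfrak u\}$. The map $F\mapsto\widehat F$ preserves finite unions and intersections, and $\widehat F$ is the Wallman space of $F$. The space $\widehat Q$ is compact, and it is Hausdorff by Step 2.

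We claim that $\widehat B$ is acyclic for every box $B$. A projection $q:B\times I\to B$ preserves closed definable sets by Step 1, so it extends continuously to the Wallman spaces. By induction and the Vietoris–Begle theorem, it suffices to show that the fibres of this extension are nonempty and acyclic.

Fix $\mathfrak u\in\widehat B$. In an elementary extension choose a point $b$ lying in all members of $\mathfrak u$. By maximality, it lies in no other closed $M$-definable subset of $B$. Let $E$ be the set of points of the extended interval $I$ that are definable over $Mb$. It is densely ordered, by (F2) applied to the images of subintervals under an arc.

Taking the fibre $F\mapsto F_b$ is a lattice homomorphism from the closed definable subsets of $B\times I$ to the lattice $\mathcal L$ of finite unions of closed intervals with endpoints in $E$. It is onto. Indeed, given $f(b)\le g(b)$ in $E$, choose an $M$-definable cell $C\subseteq B$ containing $b$ on which $f,g$ are continuous, $I$-valued, and satisfy $f\le g$. The closure of
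$$\{(x,t):x\in C,\ f(x)\le t\le g(x)\}$$
has fibre $[f(b),g(b)]$.

Since $q(F)$ is closed, $F_b\ne\varnothing$ if and only if $F$ meets $q^{-1}(F')$ for every $F'\in\mathfrak u$. The fibre over $\mathfrak u$ is therefore the Wallman space of $\mathcal L$, which is the Dedekind completion of $E$. This is a linearly ordered continuum. It is acyclic because every open cover is refined by a finite chain of intervals. The claim follows.

For each edge interval $I$, choose a continuous map $\widehat I\to[0,1]$ taking the two endpoints to $0$ and $1$. Applying these maps coordinatewise gives an equivariant map $\rho:\widehat Q\to|Q|$ that takes each $\widehat B$ into $|B|$. By Mayer–Vietoris and induction on the number of boxes, $\rho$ is a cohomology isomorphism. Both actions are free, so the Cartan–Leray spectral sequence shows that $\widehat Q/G\to|Q|/G$ is also a cohomology isomorphism. Hence
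$$H^k(G)\longrightarrow H^k(\widehat Q/G)\quad\text{is nonzero.}\tag{1}$$

**Step 4: dimension.** Suppose that $G$ acts freely on $Y=\Phi(Q)$. Let $T\subseteq Y$ consist of the lexicographically least points of the orbits. Put $Y^{(0)}=Y$, and let $Y^{(j+1)}$ be the union of the $G$-translates of the boundary of $T\cap Y^{(j)}$ in $Y^{(j)}$.

These sets are definable, invariant and closed in $Y$. By the frontier inequality [vdD, Chapter 4], applied in charts, their dimensions strictly decrease until they are empty. Thus $Y^{(k)}=\varnothing$. Also, $T$ meets $Y^{(j)}\setminus Y^{(j+1)}$ in a relatively closed set.

By descending induction we choose open definable sets $O_{k-1},\dots,O_0\subseteq Q$, each disjoint from its nontrivial translates, such that
$$\Phi^{-1}(Y^{(j)})\subseteq\bigcup_{i\ge j}GO_i .$$
At stage $j$, the set $\Phi^{-1}(T\cap Y^{(j)})\setminus\bigcup_{i>j}GO_i$ is closed and disjoint from its nontrivial translates. Step 2 gives it a neighbourhood $O_j$ with the same disjointness.

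The open sets $O_j^*=\widehat Q\setminus\widehat{Q\setminus O_j}$ are again disjoint from their nontrivial translates, and the $k$ sets $GO_j^*$ cover $\widehat Q$. An invariant partition of unity now gives an equivariant map from $\widehat Q$ to the join of $k$ copies of $G$. This join is a free $G$-complex of dimension $k-1$. The map in (1) therefore factors through zero, a contradiction. ∎

## 4. Three applications

Let $U$ be abelian of dimension $d$, and put $e=d+1$. The *increment* of a path is its final value minus its initial value.

**Theorem 4.1 (necklace splitting).** *Let $p$ be prime and $N=(p-1)d+1$. Every path in $U$ can be cut at at most $N$ points, and the pieces distributed among $p$ classes, so that the sum of the increments is the same in each class.*

*Proof.* We may assume that the path $\gamma:J\to U$ is a nonempty concatenation of arcs. Its domain $J$ is a linearly ordered graph, whose ends we call $0$ and $1$. Glue $p$ copies of $J$ at $0$ to form a star $\Sigma$. The group $G=\mathbb Z/p$ indexes and permutes its legs. For $z\in\Sigma$, let $h(z)\in J$ be its position on its leg. Put
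$$Q=\{(z_0,\dots,z_N)\in \Sigma^{N+1}:\max_i h(z_i)=1\}.$$
Radial projection identifies $|Q|$ with the join of $N+1$ copies of $G$. This is a free, $(N-1)$-connected $G$-complex, so the nonzero group $H^N(G)$ injects into $H^N(|Q|/G)$.

Set $t_{-1}=0$ and $t_i=\max_{l\le i}h(z_l)$, so that $t_N=1$. Define $\Phi:Q\to U^p$ by
$$\Phi(z)_g=\sum_{i:\ z_i\text{ lies on leg }g}\bigl(\gamma(t_i)-\gamma(t_{i-1})\bigr).$$
If $z_i$ is the centre of the star, its term is zero. Hence $\Phi$ is well defined and continuous. It is definable, and equivariant for cyclic permutation of the coordinates.

The coordinates of $\Phi(z)$ sum to $\gamma(1)-\gamma(0)$, so $\dim\Phi(Q)\le(p-1)d<N$. By Proposition 3.1, some $\Phi(z)$ has nontrivial stabilizer. Since $p$ is prime, all its coordinates are equal. Cut at $t_0,\dots,t_{N-1}$. ∎

The next lemma is a substitute for linear dependence.

**Lemma 4.2.** *Let $Y\subseteq U$ be path connected, with $0\in Y=-Y$. Given $x_1,\dots,x_{e+1}\in Y$ and an integer $L\ge1$, there are integers $k_i$ with*
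$$\max_i|k_i|=L,\qquad 2\sum_i k_ix_i\in Y_{2e}.$$

*Proof.* We may assume that all $x_i$ are nonzero. Choose a path in $Y$ from $0$ to $x_i$. Concatenate its translates by $0,x_i,\dots,(L-1)x_i$ to obtain $\gamma_i:J_i\to U$. Glue two copies of $J_i$ at their initial points to form $\Sigma_i$, and let $\phi_i:\Sigma_i\to U$ be $\gamma_i$ on one leg and $-\gamma_i$ on the other.

Let $Q\subseteq\prod_i\Sigma_i$ consist of the points with some coordinate at the far end of a leg. Exchanging the legs makes $|Q|$ the antipodal sphere $S^e$. The map $\Phi(z)=\sum_i\phi_i(z_i)$ is odd and $e>d$. Proposition 3.1 therefore gives $z\in Q$ with $2\Phi(z)=0$.

One summand of $\Phi(z)$ is exactly $\pm Lx_i$. Each of the other $e$ summands lies in $k_ix_i+Y$ for some $|k_i|\le L$. The result follows. ∎

Over fields, the following bound was obtained in [BEM] using Hopf algebras.

**Lemma 4.3.** *The $n$-torsion subgroup $U^0[n]$ has at most $n^d$ elements.*

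*Proof.* Since $|U^0[ab]|\le|U^0[a]|\,|U^0[b]|$, we may take $n=p$ prime. Suppose that $\tau_1,\dots,\tau_r$ form a basis of a subgroup $G\cong(\mathbb Z/p)^r$ of $U^0$.

Choose a path from $0$ to $\tau_i$. Its $p$ translates by multiples of $\tau_i$ form a map $\phi_i:C_i\to U$ from a cycle. Let $G$ rotate $C_i$ through its $i$th coordinate. On $Q=\prod_iC_i$, the map $\Phi=\sum_i\phi_i$ is equivariant for the free action of $G$ on $U$ by translation.

The space $|Q|/G$ is an $r$-torus. The coordinate characters of $G$ pull back to a basis of its first cohomology, whose product is nonzero in degree $r$. Proposition 3.1 gives $r\le d$. ∎

**Remark 4.4.** These three results also hold for ordinary continuous paths in an abelian Lie group. In each proof, $\Phi$ takes values in a $G$-manifold: either $U$ or a fibre of the sum map $U^p\to U$. The quotient of its free locus is a manifold, with no cohomology above its dimension. This replaces Proposition 3.1. The proof of Theorem B below uses only these three results, so it applies to Lie groups too.

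## 5. Proofs of Theorems A, B and C

### Proof of Theorem A(1)

Join $0$ to $x$ by a path, using Lemma 2.1. Theorem 4.1 gives $x\in[p]U$ for every prime $p$. ∎

### Proof of Theorem B(1)

Let $p$ be prime and $x\in A_{pj+e}$. Then $x$ is the increment of a concatenation of $pj+e$ translates of paths in $X$. Apply Theorem 4.1, and also cut at the junctions between these paths. Every resulting piece has increment in $A$. The number of pieces is at most
$$pj+e+(p-1)d+1\le p(j+e).$$
Some class therefore contains at most $j+e$ pieces. The sum $y$ of their increments satisfies $py=x$, and lies in $A_{j+e}$ because $0\in A$.

This proves the statement for primes. The general case follows by induction, since $A_{pnj+e}\subseteq[p]A_{nj+e}\subseteq[pn]A_{j+e}$. ∎

### Proof of Theorem B(2)

Put $m=e+1=d+2$ and $Y=A_{2m}$. This set is symmetric and path connected, and contains $0$. Define
$$c_j=2e(4m+1)^{m-j}\quad(0\le j\le m),\qquad L=c_0 .$$
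Call $(x_1,\dots,x_j)\in Y^j$ *independent* if $2\sum_i k_ix_i\notin Y_{c_j}$ for every integer vector with $\max_i|k_i|=L$. The empty tuple is independent. By Lemma 4.2, no $m$-tuple is. Fix an independent tuple of maximal length $j<m$.

For each $x\in Y$, maximality gives an integer vector $(k_1,\dots,k_j,k)$ of supremum norm $L$ such that
$$2\Bigl(kx+\sum_i k_ix_i\Bigr)\in Y_{c_{j+1}} .\tag{2}$$
We claim that
$$2|k|\ge c_j-c_{j+1}=4mc_{j+1}.\tag{3}$$
This is clear if $|k|=L$. Otherwise $\max_i|k_i|=L$, while (2) gives $2\sum_i k_ix_i\in Y_{c_{j+1}+2|k|}$. Independence then implies (3).

Suppose that $x,x'\in Y$ are assigned the same vector, and put $n=2|k|$. Subtracting their relations (2), and using (3) and part (1), we get
$$n(x-x')\in Y_{2c_{j+1}}=A_{4mc_{j+1}}\subseteq A_{n+e}\subseteq[n]A_m .$$
All these sumsets lie in $U^0$, so $x-x'\in A_m+U^0[n]$.

There are at most $(2L+1)^m$ vectors, and $|U^0[n]|\le(2L)^d$ by Lemma 4.3. Hence $Y$ is covered by at most $\kappa(d)=(2L+1)^m(2L)^d$ translates of $A_m$. ∎

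### Proof of Theorem A(2)

First consider a subgroup $V=\bigcup_nA_n$, where $A=X-X$ and $X$ is definable and path connected. By Theorem B(2), $A_{2m}\subseteq F+A_m$ for a finite $F\subseteq V$. Thus
$$V=\Lambda+A_m,\qquad \Lambda=\langle F\rangle .\tag{4}$$

Define the word length $\|x\|=\min\{n:x\in A_n\}$ and the stable length $\nu(x)=\lim_n\|nx\|/n$. The latter is subadditive and satisfies $\nu(nx)=|n|\nu(x)$. We compare them by a doubling argument, as in Burago's work on periodic metrics [Bu].

By Theorem B(1), for each $x\in V$ there is $y\in V$ with $2y=2x$ and $\|y\|\le\lceil\|2x\|/2\rceil+e$. The difference $x-y$ lies in the finite group $V[2]$. Hence there is a constant $c$ such that $\|x\|\le\frac12\|2x\|+c$ for all $x\in V$. Iterating gives
$$\nu(x)\le\|x\|\le\nu(x)+2c .\tag{5}$$

The restriction of $\nu$ to $\Lambda$ induces a seminorm on the finite-dimensional space $\Lambda\otimes\mathbb R$. Let $E$ be the normed quotient by its null space. Choose $\lambda_1,\dots,\lambda_k\in\Lambda$ whose images form a basis of $E$. Then $\Gamma_V=\bigoplus_i\mathbb Z\lambda_i$ maps isomorphically onto a full lattice of $E$.

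By the first inequality in (5), $\Gamma_V\cap A_n$ is finite for every $n$. By the second, all elements of $\Lambda$ lie within a bounded word distance of $\Gamma_V$. With (4), this gives $V=\Gamma_V+A_{n_0}$ for some $n_0$.

Now let $U$ be any definably generated abelian group. Partition a definable generating set into finitely many path-connected definable pieces $P_i$, and choose $a_i\in P_i$. Apply the preceding argument to $X=\bigcup_i(P_i-a_i)$. The quotient $U/V$ is finitely generated. Choose $b_1,\dots,b_l$ whose classes form a basis of a free abelian subgroup of finite index, and put
$$\Gamma=\Gamma_V\oplus\mathbb Zb_1\oplus\dots\oplus\mathbb Zb_l .$$

Then $U=\Gamma+D$, where $D$ is a finite union of translates of $A_{n_0}$. Since $U/V$ is countable, saturation shows that every definable subset of $U$ is covered by finitely many sets $u+A_n$. Each of these meets $\Gamma$ in a finite set, because $\Gamma\cap A_{2n}=\Gamma_V\cap A_{2n}$ is finite. So $\Gamma$ is a lattice. ∎

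### Proof of Theorem C

Suppose that $\Gamma$ is a lattice and $U=\Gamma D$. Conjugating an element of $\Gamma$ along a path gives a continuous definable map with finite image, which is constant. By Lemma 2.1, $\Gamma$ is central. The subgroup $\langle D\rangle$ has countable index, so it is compatible by saturation. It is open because $\dim D=\dim U$. By connectedness it equals $U$.

Conversely, enlarge $D$ to a symmetric definable generating set $X$ containing $1$. The centre $Z(U)$ is the centralizer of $X$, so it is compatible. Let $Z_0$ be generated by the definable set $Z(U)\cap XXX$.

For $x,y\in X$, write $xy=x'z$ with $x'\in X$ and $z$ central. Then $z\in Z_0$. Hence $U=XZ_0$, and $Z(U)=(Z(U)\cap X)Z_0=Z_0$.

The centre is thus definably generated, and has a lattice by Theorem A(2). Since the centre is compatible and $U=D\cdot Z(U)$, this is also a lattice in $U$. ∎

**Example.** Without commutativity even a generic set can fail to exist; compare the question in [BEP, §1]. Take an infinite $t>0$ in a real closed field. Let $X(n)$ consist of the maps $x\mapsto ax+b$ with $t^{-n}\le a\le t^n$ and $|b|\le t^n$. Their union is a connected group generated by $X(1)$. A left translate of $X(n)$ meets the translation subgroup in an interval of length at most $2t^{2n}$. So finitely many such translates cannot cover $X(2n+1)$.

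## 6. The classification of Nash groups

In this section *definable* means semialgebraic over $\mathbb R$. Since $\mathbb R$ is not saturated, a locally definable group comes with a presentation as an increasing union of definable sets. Its definable subsets are, by convention, those contained in a member of this union [BEM, §2]. The construction of the quotient by a lattice is unchanged.

### 6.1. Standard facts

- **(N1)** Semialgebraic groups have canonical Nash structures, for which semialgebraic homomorphisms are Nash and semialgebraic subgroups are closed [P1], [P2, §2.2]. A homomorphism of locally Nash groups that is semialgebraic near the identity is locally Nash [BVO, §2].
- **(N2)** Torsion-free semialgebraic groups are contractible, and their semialgebraic quotient groups are torsion-free [PS2]. Every connected Nash group has a cocompact torsion-free semialgebraic subgroup [C].
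- **(N3)** The group $H'$ equals $[\mathbf H,\mathbf H](\mathbb R)^0$, and its elements are products of a bounded number of commutators of $H$. For linear groups the bound is in [Ba, §3]. The general case follows because $\mathbf H$ is the product of its centre and its largest connected affine subgroup, by Rosenlicht's decomposition.
- **(N4)** A torsion-free semialgebraic subgroup of a commutative real algebraic group is semialgebraically isomorphic to $\mathbb R^a\times\mathbb R_{>0}^b$. This follows from (N2) and Chevalley's theorem, by which its Zariski closure is an extension of a group with compact real points by $\mathbb G_a^a\times\mathbb G_m^b$. By linear algebra, each of its semialgebraic subgroups has a complement that is a product of coordinate factors.

Let $G$ be a connected Nash group, with universal cover $\pi:\widetilde G\to G$. Partition $G$ into finitely many Nash cells. Then $\widetilde G$ is presented by the finite unions of lifted cells. We record three observations.

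**(L1)** *A continuous map to $\widetilde G$ whose projection to $G$ is semialgebraic is definable.* Partition its domain into finitely many connected semialgebraic pieces, each projecting into one cell. Each piece then maps into one lifted cell.

It follows that $\widetilde G$ is a locally definable group and that lifts of torsion-free semialgebraic subgroups are definable. Also, every compact set lies in a compact definable set. Below, $K,K',K_0$ denote compact definable sets.

**(L2)** *If $D,E\subseteq\widetilde G$ are definable and $\pi D\subseteq\pi E$, then $D\subseteq\Delta E$ for a finite $\Delta\subseteq\ker\pi$.* Take $\Delta=\ker\pi\cap DE^{-1}$.

**(L3)** *Every locally Nash homomorphism $f:\widetilde G\to\widetilde H$ is definable on definable sets.* Since $\mathbf H$ is quasi-projective, $H$ is a Nash submanifold of some $\mathbb R^N$. On a lifted Nash cell, each coordinate of $\pi f$ is analytic and locally algebraic. By analytic continuation it satisfies one polynomial equation on the whole cell, so it is semialgebraic [BCR, Proposition 8.1.8]. Now apply (L1).

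### 6.2. Proof of Theorem D(2)

Let $(\mathbf H,B,\Gamma)$ be admissible. We first show that for every $K\subseteq\widetilde H$ there is $K'$ with
$$BK\subseteq K'B .\tag{6}$$
The set $D=\{k^{-1}bkb^{-1}:k\in K,\ b\in B\}$ is definable and projects into $H'$. By (i) and (L2), it lies in some $K_0B$. The identity $bk=k(k^{-1}bkb^{-1})b$ proves (6).

By (6), products and inverses of sets of the form $KB$ lie in sets of the same form. These sets therefore present a locally definable group $W_B$, with underlying group $\widetilde H$.

By (ii), $\Gamma$ meets each $KB$ in a finite set, and $\Gamma KB=\widetilde H$ for some $K$. So $\Gamma$ is a lattice in $W_B$. Define
$$G(\mathbf H,B,\Gamma)=W_B/\Gamma .$$
This is a semialgebraic group, hence a Nash group. The quotient map is semialgebraic and injective near the identity. By (N1), the Nash structure is compatible with the locally Nash structure of $\widetilde H/\Gamma$.

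Conversely, let $G$ be a connected Nash group and let $f:\widetilde G\to\widetilde H$ be any locally Nash isomorphism. Such $\mathbf H$ and $f$ exist by [HP]; for a given compatible structure on $\widetilde H/\Gamma$, take the identity. Choose a cocompact torsion-free semialgebraic subgroup $B_0\le G$, and lift it to $\widetilde G$. Put
$$B=\pi f(B_0),\qquad \Gamma=f\bigl(\ker(\widetilde G\to G)\bigr).$$
By (L3) and (N2), $B$ is semialgebraic and torsion-free. Its lift is $f(B_0)$. Condition (ii) holds because $\widetilde G/B_0\to G/B_0$ is a regular covering of a compact manifold, with deck group $f^{-1}(\Gamma)$.

By (L2), every definable subset of $\widetilde G$ lies in some $KB_0$. The set of commutators of $\widetilde G$ is definable, since a commutator depends only on the images of its arguments in $G$. Hence, for each $n$, the products of $n$ commutators lie in some $KB_0$. Applying $\pi f$ and (N3) gives (i).

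Finally, $f$ maps each $KB_0$ definably and bijectively onto $f(K)B$. It is therefore an isomorphism $\widetilde G\to W_B$ of locally definable groups. It induces a semialgebraic, hence Nash, isomorphism $G\cong G(\mathbf H,B,\Gamma)$. ∎

### 6.3. Proof of Theorem D(3)

The condition on the graph of $df$ says exactly that $f$ is locally Nash. Indeed, the Zariski closure of the germ of the graph of a Nash local homomorphism is an algebraic subgroup of the same dimension. Conversely, an algebraic subgroup with that Lie algebra agrees with the graph near the identity.

So let $f$ be locally Nash with $f(\Gamma_1)\subseteq\Gamma_2$, and let $\bar f$ be the induced map. We claim that $\bar f$ is Nash if and only if
$$f(B_1)\subseteq KB_2\quad\text{for some }K.\tag{7}$$

If (7) holds, then $f:W_{B_1}\to W_{B_2}$ is locally definable by (L3), so $\bar f$ is semialgebraic. Conversely, suppose that $\bar f$ is semialgebraic. Compose the induced map $B_1\to W_{B_2}/\Gamma_2$ with a semialgebraic section into some $KB_2$. The composite is continuous on each of finitely many connected pieces of $B_1$. On each piece it differs from $f$ by a constant element of $\Gamma_2$. This gives (7).

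If $\pi f(B_1)\subseteq H_2'B_2$, then (7) follows from (i) and (L2). If (7) holds, the image of $B_1$ in the Nash group $H_2/H_2'B_2$ is semialgebraic, torsion-free and relatively compact. It is therefore trivial. ∎

### 6.4. Proof of Theorem D(1)

For a torsion-free semialgebraic $B\le H$, the subgroup $ZB=\pi^{-1}(Z(H)B)$ is closed. Thus $\widetilde H/B\to H/Z(H)B$ is a principal bundle with group $Z/(Z\cap B)$. It follows that (ii) is equivalent to:

- **(ii′)** $H/Z(H)B$ is compact, and $Z\cap B\to Z/\Gamma$ is proper with cocompact image.

Put $C=S\cap H'$.

*Necessity.* By part (2), there is an admissible triple $(\mathbf H,B,\Gamma)$. By (i), the closed subset $CB/B$ of $H/B$ is compact. So the torsion-free group $C/(C\cap B)$ is compact, and hence trivial. Therefore
$$C\subseteq Z\cap B\subseteq S,$$
and both conditions follow from (ii′).

*Sufficiency.* Among the semialgebraic subgroups $T$ with $C\subseteq T\subseteq S$ for which $T\to Z/\Gamma$ is proper, choose one of maximal dimension. By (N4), $S$ is a product of one-dimensional semialgebraic subgroups $S_i$.

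A one-parameter subgroup of a Lie group is either properly embedded or relatively compact. If $S_i\to Z/\Gamma T$ were proper, then $TS_i$ would contradict maximality. Hence $S$ has relatively compact image in $Z/\Gamma T$. Since $Z/\overline{\Gamma S}$ is compact, so is $Z/\Gamma T$.

By (N2), choose a cocompact torsion-free semialgebraic subgroup $P\le H$. Replacing it by $PS$, we may assume that $S\subseteq P$. Let $q:\mathbf H\to\mathbf H/[\mathbf H,\mathbf H]$ be the quotient map. The group $S\cap\ker q$ is connected by (N2), so it equals $C$. By (N4), write $q(P)=q(S)\times E$ with $E$ semialgebraic, and set
$$B=\{b\in P:q(b)\in q(T)E\}.$$

Then $BS=P$, so $H/Z(H)B$ is compact. Also $B\cap Z(H)=B\cap S=TC=T$. Thus (ii′) holds.

Finally, $H'P$ is a semialgebraic subgroup and so is closed. Hence $H'/(H'\cap P)\cong H'P/P$ is compact. Since $H'\cap P\subseteq B$, condition (i) holds. The triple is admissible, and part (2) gives the Nash structure. ∎
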